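\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Short Splitting Formulae of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the exponential of a sum has splitting formulae of every order whose coefficients lie in an arbitrarily narrow sector about the positive real axis. This answers a question of Blanes, Casas, Chartier and Murua. Order $p$ is reached with $p^{O(\log p)}$ factors instead of exponentially many, and the same bound holds with real coefficients. Consequently, product formulae simulate Hamiltonian dynamics at a cost quasi-polynomial in the number of accurate digits. The proof treats a splitting as a complex signature and cancels its errors by means of roots of unity.
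\end{abstract}

\section{Introduction and main result}

Around 1990, Suzuki \cite{Suzuki90} and Yoshida \cite{Yoshida90} found that the exponential of a sum can be matched to any order by a product of exponentials of the summands. Let $A_1,\dots,A_m$ ($m\ge2$) be non-commuting letters, let $X\triangleq A_1+\cdots+A_m$, and let $I_q$ be the ideal of complex formal series in these letters having no terms of degree less than $q$. A \textit{splitting} with $s$ factors is a product
\begin{equation}\label{eq: splitting}
S=e^{c_1A_{i_1}}e^{c_2A_{i_2}}\cdots e^{c_sA_{i_s}},\qquad c_j\in\C,
\end{equation}
and a series $S$ has \textit{order} $p$ if $S-e^X\in I_{p+1}$. The formulae of Suzuki and Yoshida are compositions. Let $\delta_\gamma$ be the dilation which multiplies terms of degree $k$ by $\gamma^k$. We say that a \textit{scheme} $(\gamma_1,\dots,\gamma_s)\in\C^s$ \textit{raises order $r$ to order $p$} if $(\delta_{\gamma_1}S)\cdots(\delta_{\gamma_s}S)$ has order $p$ for every series $S$ of order $r$, in any number of letters. See \cite{BCM24} for a survey of the subject.

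These formulae have two well-known drawbacks. The first is that they run backwards in time, which rules out parabolic equations. By a theorem of Sheng \cite{Sheng89} and Suzuki \cite{Suzuki91}, every real splitting of order at least three has a negative coefficient. However, an analytic semigroup can be evaluated at complex times in a sector
\[
\Sigma_\theta\triangleq\{z\in\C\setminus\{0\}:|\arg z|\le\theta\},
\]
where $\theta\in(0,\pi/2)$ depends on the generator. Castella, Chartier, Descombes and Vilmart \cite{CCDV09} and Hansen and Ostermann \cite{HO09} constructed splittings of orders up to $14$ whose coefficients all have positive real part. Blanes, Casas, Chartier and Murua \cite{BCCM13} showed that the recursions used there cannot pass order $14$. They went beyond it by other compositions, and left open whether every order can be attained. The closest result in this direction that we know of is due to Beauchard, Laurent and Marbach \cite{BLM24}.

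\begin{thm}[\cite{BLM24}]\label{thm: BLM}
Let $m=2$. For every $p$ there is a splitting of order $p$ in which the coefficients of $A_1$ are non-negative real numbers and those of $A_2$ are complex numbers.
\end{thm}

\begin{rem}
Theorem \ref{thm: BLM} does not restrict the arguments of the coefficients of $A_2$, so it does not cover two dissipative operators. It will not be used below.
\end{rem}

The second drawback is length. The recursions of Suzuki and Yoshida multiply the number of factors by about three or five in order to gain two orders. To our knowledge, all earlier constructions of splittings of arbitrary order $p$, real or complex, use exponentially many factors in $p$. Our main result deals with both points.

\begin{thm}\label{thm: main}
There is an absolute constant $C$ such that the following hold for all $m,p\ge2$ and $0<\theta<\pi/2$.

(i) There is a splitting of order $p$ with all coefficients in $\Sigma_\theta$ and with at most
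\[
K_{m,\theta}\exp\left(C\theta^{-1}(\log p)^2\right)
\]
factors, where $K_{m,\theta}$ does not depend on $p$.

(ii) Let $1\le r<p$. If $\theta>\frac{\pi}{2r+2}$, there is a scheme with at most $\exp(C_{r,\theta}(\log p)^2)$ entries, all in $\Sigma_\theta$, which raises order $r$ to order $p$. If $\theta<\frac{\pi}{2r+2}$, no scheme with entries in $\Sigma_\theta$ does so.

(iii) There is a splitting of order $p$ with real coefficients and with at most $m\exp(C(\log p)^2)$ factors, such that $\sum_{j:\,i_j=i}|c_j|\le2$ for each $i$.
\end{thm}

For instance, compositions of the second order Strang splitting attain every order as soon as $\theta>\pi/6$. Part (iii) has the following consequence for quantum simulation.

\begin{cor}\label{cor: simulation}
Let $H_1,\dots,H_m$ be bounded self-adjoint operators on a Hilbert space, let $t>0$ and $0<\varepsilon\le1$, and let $\tau\ge t\sum_i\|H_i\|$ be a positive integer. Then $e^{-\ii t(H_1+\cdots+H_m)}$ is within $\varepsilon$, in operator norm, of a product of at most
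\[
m\tau\exp\left(C\left(\log\log\frac{16\tau}{\varepsilon}\right)^2\right)
\]
unitaries $e^{-\ii c_jtH_{i_j}}$. Here $C$ is absolute, and the real numbers $c_j$ and the indices $i_j$ depend only on $m,\tau,\varepsilon$.
\end{cor}

For fixed $m$, the best earlier bound for such products known to us is $\tau\exp(O(\sqrt{\log(\tau/\varepsilon)}))$, due to Berry, Ahokas, Cleve and Sanders \cite{BACS07}. Logarithmic dependence on $1/\varepsilon$ is available from algorithms which use auxiliary registers and controlled operations (cf.\ \cite{BCCKS15,LC17}). Corollary \ref{cor: simulation} uses neither.

The bounds in Theorem \ref{thm: main} go against a count of parameters. There is one order condition for each basis element of the free Lie algebra up to degree $p$, and so for large $p$ our splittings satisfy far more equations than they have coefficients.

Our approach is suggested by the work of Boedihardjo and Geng \cite{BG19} on the signature of a path. The product (\ref{eq: splitting}) is the signature of an axis-parallel path in $\C^m$, and $e^X$ is the signature of the diagonal segment. To show that certain components of a signature cannot vanish, they complexify the path, dilate it by a root of unity and test it against holomorphic polynomials. Their main obstacle is that, by Cauchy's theorem, the complex signature does not detect a deformation of a path inside a complex line. We use the same devices to make components vanish, and the freedom to deform inside the line $\C X$ becomes our main tool.

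\section{Proof of the Main Theorem}

The argument has an algebraic part and an analytic part. The algebraic part produces formulae of any fixed order in a prescribed sector, with no control on their length. The analytic part doubles the order of a given formula at a moderate cost in length and in angle. The real statement (iii) needs only the analytic part.

\subsection{The algebraic ingredient}

Fix $p$. In the next lemma we work in the free associative algebra over $\C$ on letters $X,Y_1,\dots,Y_d$, modulo words of length greater than $p$. For $u\in\C^d$ we write $u\cdot Y\triangleq\sum_i u^iY_i$.

\begin{lem}\label{lem: closing}
Let $U$ be an open neighbourhood of $0$ in $\C^d$, and let
\[
W(u)=\exp\Big(X+u\cdot Y+\sum_{k=2}^pQ_k(u)\Big),\qquad u\in U,
\]
where $Q_k(u)$ is a homogeneous Lie polynomial of degree $k$ depending holomorphically on $u$. Then there exist $n\ge1$ and $u_1,\dots,u_n\in U$ such that $W(u_1)\cdots W(u_n)=e^{nX}$.
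\end{lem}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra generated by the letters and $\mathfrak n$ its ideal generated by the $Y_i$. Then $\mathfrak g=\C X\oplus\mathfrak n$ and $[\mathfrak g,\mathfrak g]\subseteq\mathfrak n$. Put $V(u)\triangleq\exp(X+u\cdot Y)$ for $u\in\C^d$. For a sequence $\mathbf u=(u_1,\dots,u_n)$ put
\[
F_n(\mathbf u)\triangleq V(u_1)\cdots V(u_n)e^{-nX}.
\]
This is a holomorphic map into the Lie group $\exp\mathfrak n$.

We first find a point at which some $F_n$ is a submersion. Let $L(\mathbf u)\subseteq\mathfrak n$ be the image of $(dF_n)F_n^{-1}$ at $\mathbf u$. Appending entries to $\mathbf u$ can only enlarge this space. Choose $n$ and $\mathbf u$ so that its dimension is maximal, and let $g=V(u_1)\cdots V(u_n)$. Append an arbitrary sequence followed by the entry $0$, and differentiate in this last entry. By maximality,
\[
\Ad(gg')Z_i\in L(\mathbf u),\qquad Z_i\triangleq\frac{e^{\ad X}-1}{\ad X}Y_i,
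\]
for every finite, possibly empty, product $g'$ of elements $V(u)$. The span $L'$ of all the vectors $\Ad(g')Z_i$ is invariant under each unipotent map $\Ad V(u)$, hence under its logarithm $\ad(X+u\cdot Y)$. Thus $L'$ is an ideal of $\mathfrak g$. It contains $Y_i$, which is obtained from $Z_i$ by applying a polynomial in $\ad X$. Therefore $L'=\mathfrak n$, and $L(\mathbf u)\supseteq\Ad(g)\mathfrak n=\mathfrak n$.

Next we extend $\mathbf u$ so that $F_n(\mathbf u)=1$. For $\lambda\ne0$, let $\rho_\lambda$ be the automorphism which fixes $X$ and multiplies each $Y_i$ by $\lambda$. Then $\rho_\lambda V(u)=V(\lambda u)$. Suppose that
\[
g=e^{nX}+E+(\text{words of length greater than }k),
\]
where $E$ is homogeneous of degree $k\le p$. This always holds with $k=1$. Setting all $Y_i$ to zero turns $g$ into $e^{nX}$, so each word in $E$ contains between $1$ and $p$ letters $Y_i$. With $\omega=e^{2\pi\ii/(p+1)}$ it follows that $\sum_{j=0}^p\rho_{\omega^j}E=0$, whence
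\[
g\,(\rho_\omega g)\cdots(\rho_{\omega^p}g)=e^{(p+1)nX}+(\text{words of length greater than }k).
\]
The left side is the product associated with $(\mathbf u,\omega\mathbf u,\dots,\omega^p\mathbf u)$. Doing this for $k=1,\dots,p$ gives a sequence, again written $\mathbf u=(u_1,\dots,u_n)$, with $F_n(\mathbf u)=1$. It begins with the original sequence, so $F_n$ is a submersion there. Since $F_n(\lambda\mathbf v)=\rho_\lambda F_n(\mathbf v)$ for all $\mathbf v$, both properties persist when $\mathbf u$ is multiplied by a small $\lambda>0$. We may thus assume that $\mathbf u\in U^n$.

Finally, set $V_s(u)\triangleq\exp(X+u\cdot Y+\sum_ks^{k-1}Q_k(u))$. The map
\[
(s,\mathbf v)\mapsto V_s(v_1)\cdots V_s(v_n)e^{-nX}\in\exp\mathfrak n
\]
is holomorphic and equals $F_n$ at $s=0$. By the implicit function theorem, it takes the value $1$ at some $(1/\nu,\mathbf v)$ with $\nu$ a positive integer and $\mathbf v\in U^n$. The automorphism multiplying every letter by $\nu$ sends $V_{1/\nu}(v)$ to $W(v)^\nu$. Hence $W(v_1)^\nu\cdots W(v_n)^\nu=e^{n\nu X}$.
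\end{proof}

\begin{rem}
The maximal rank argument is standard in control theory (cf.\ Krener \cite{Krener74}). Cancelling terms one degree at a time with a finite symmetry group goes back to Sussmann \cite{Sussmann87}, and controllability with complex controls is the route to Theorem \ref{thm: BLM} in \cite{BLM24}. The additional point here is that the drift is the whole sum $X$, so that the controls can be scaled into any neighbourhood of zero.
\end{rem}

\begin{lem}\label{lem: existence}
Let $p\ge1$ and $0<\theta<\pi/2$.

(a) There is a splitting of order $p$ with all coefficients in $\Sigma_\theta$. The coefficients of $A_1$ can be taken real and positive.

(b) If $r\ge1$ and $\theta>\frac{\pi}{2r+2}$, there is a scheme with entries in $\Sigma_\theta$ which raises order $r$ to order $p$.
\end{lem}

\begin{proof}
(a) Take $X,A_2,\dots,A_m$ as free generators. Apply Lemma \ref{lem: closing} to
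\[
W(u)=e^{A_1}e^{(1+u^2)A_2}\cdots e^{(1+u^m)A_m},\qquad u=(u^2,\dots,u^m),
\]
with $U$ so small that each $1+u^i$ lies in $\Sigma_\theta$. Then apply $\delta_{1/n}$.

(b) We may assume $p>r$. Let $\Sigma$ be the interior of $\Sigma_\theta$ and put $v(\gamma)\triangleq(\gamma^{r+1},\dots,\gamma^p)$. No non-zero function $\re\sum_{k=r+1}^pb_k\gamma^k$ is non-negative on $\Sigma$. Indeed, let $k$ be the least index with $b_k\ne0$. Since $2k\theta>\pi$, we have $\re(b_k\gamma^k)<0$ along some ray in $\Sigma$, and this term dominates near the origin. The convex cone generated by $v(\Sigma)$ therefore lies in no half-space, and so it is all of $\C^{p-r}$.

Fix distinct points $\beta_1,\dots,\beta_p\in\Sigma$. There are finitely many $\beta_j'\in\Sigma$ and $\lambda_j>0$ with
\[
\sum_iv(\beta_i)+\sum_j\lambda_jv(\beta'_j)=0.
\]
The matrix $(k\beta_i^{k-1})_{1\le k,i\le p}$ is invertible. Hence we can make the $\lambda_j$ rational and restore the equality by slightly moving the $\beta_i$. Clear the denominators by repeating points, adjoin the complex conjugates of all points, and divide every point by the sum of all of them, which is positive. We obtain a point of $\Sigma^s$, for some $s$, at which the map
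\[
(\gamma_1,\dots,\gamma_s)\mapsto\Big(\sum_i\gamma_i,\ \sum_iv(\gamma_i)\Big)
\]
takes the value $(1,0)$. The map is a submersion there, because $p$ of the coordinates are distinct. So there are holomorphic functions $\gamma_i(u)\in\Sigma$, defined near $0\in\C^{p-r}$, with $\sum_i\gamma_i(u)=1$ and $\sum_iv(\gamma_i(u))=u$.

Apply Lemma \ref{lem: closing}, with letters $X,Y_{r+1},\dots,Y_p$, to
\[
W(u)=\prod_{i=1}^s\exp\Big(\gamma_i(u)X+\sum_{k=r+1}^p\gamma_i(u)^kY_k\Big).
\]
If $S$ has order $r$, then $\log S=X+\sum_{k>r}S_k$ with $S_k$ homogeneous of degree $k$. Substituting $S_k$ for $Y_k$ turns $W(u)$ into $\prod_i\delta_{\gamma_i(u)}S$ modulo $I_{p+1}$. Thus the numbers $\gamma_i(u_j)/n$ form the required scheme.
\end{proof}

\subsection{The analytic ingredient}

We now turn to the length. Suppose that $S-e^X\in I_q$, and apply $S$ along the edges of a polygon from $0$ to $1$ in the complex time plane. The exact flow does not depend on the polygon. Below degree $2q$ the errors made on different edges do not interact, and we shall see that their sum is governed by at most $q^2$ scalar moments of the polygon, however complicated $S$ may be. That compositions of a high order method have few order conditions is familiar (cf.\ McLachlan \cite{McLachlan95}, and the passage from order $8$ to order $16$ in \cite{BCCM13}). Our task is to solve these conditions for all $q$, with few edges and with control on each step.

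\begin{defn}
A \textit{polygon} $\Gamma$ consists of vertices $0=v_0,v_1,\dots,v_s=1$ in $\C$ and a sign $\sigma_j=\pm1$ for each edge $(v_{j-1},v_j)$. The \textit{base} $t_j$ and the \textit{step} $\gamma_j$ of this edge are
\[
(t_j,\gamma_j)\triangleq\begin{cases}(v_{j-1},\,v_j-v_{j-1}),&\sigma_j=1,\\ (v_j,\,v_{j-1}-v_j),&\sigma_j=-1.\end{cases}
\]
We set
\[
S^\Gamma\triangleq(\delta_{\gamma_1}S)^{\sigma_1}\cdots(\delta_{\gamma_s}S)^{\sigma_s},\qquad M_{kl}(\Gamma)\triangleq\sum_{j=1}^s\sigma_j\gamma_j^kt_j^l.
\]
Let $\mathcal J_q\triangleq\{(k,l)\in\mathbb Z^2:q\le k<2q,\ 0\le l<q\}$. The polygon is \textit{$q$-balanced} if $M_{kl}(\Gamma)=0$ for all $(k,l)\in\mathcal J_q$.
\end{defn}

If $S$ is a splitting, then so is $S^\Gamma$, with $s$ times as many factors.

\begin{lem}\label{lem: doubling}
If $S-e^X\in I_q$ and $\Gamma$ is $q$-balanced, then $S^\Gamma-e^X\in I_{2q}$.
\end{lem}

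\begin{proof}
Write $S=(1+E)e^X$ and $E=\sum_{k\ge q}E_k$, with $E_k$ homogeneous of degree $k$. For either sign,
\[
e^{v_{j-1}X}(\delta_{\gamma_j}S)^{\sigma_j}e^{-v_jX}=\left(1+e^{t_j\ad X}\delta_{\gamma_j}E\right)^{\sigma_j}.
\]
Multiply these identities in order. Since $I_qI_q\subseteq I_{2q}$, we obtain
\[
S^\Gamma e^{-X}\equiv1+\sum_{k\ge q,\ k+l<2q}\frac{M_{kl}(\Gamma)}{l!}(\ad X)^lE_k=1\pmod{I_{2q}}.\qedhere
\]
\end{proof}

The next lemma says that a nearly balanced polygon can be made balanced, provided that it contains a grid of suitably spread edges.

\begin{lem}\label{lem: correction}
There is an integer $R\ge2^{24}$ with the following property. Let $q\ge2$ and $0<h\le1$, and let $\Gamma$ be a polygon such that
\begin{equation}\label{eq: small moments}
|M_{kl}(\Gamma)|\le h^kR^{-q/3},\qquad(k,l)\in\mathcal J_q.
\end{equation}
Suppose that $\Gamma$ contains $q^2$ disjoint pairs of consecutive positive edges, indexed by $1\le a,b\le q$, in which the first edge has base $t_{ab}$ and step $hx_a$ and the second has step $h/R$. Suppose also that, for all indices,
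\begin{equation}\label{eq: grid}
\tfrac14\le|x_a|\le1,\quad|t_{ab}|\le2,\quad|x_a-x_{a'}|\ge\frac{|a-a'|}{10q},\quad|t_{ab}-t_{ab'}|\ge\frac{|b-b'|}{10q}.
\end{equation}
Then $\Gamma$ can be made $q$-balanced by moving the middle vertex of each pair through a distance of at most $hR^{-q/4}$. If all vertices are real, they can be kept real.
\end{lem}

The proof is a contraction argument and is given in the appendix. This absolute constant $R$ is fixed from now on.

\subsubsection{The real case}

When negative edges are allowed, the grid can be inserted without affecting the moments, since we may traverse it and then retrace it.

\begin{lem}\label{lem: real polygon}
For every $q\ge2$ there is a $q$-balanced polygon with real vertices and at most $20Rq^3$ edges, such that $\sum_j|\gamma_j|\le1+\frac1{4q}$.
\end{lem}

\begin{proof}
Let $h=1/(16q^3)$ and $n=R/h$. Start from the polygon with vertices $j/n$ ($0\le j\le n$) and positive edges. Put $x_a=(q+a)/(2q)$ and $t_{ab}=b/q$. For each $(a,b)$, insert at the vertex $b/q$ the positive edges
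\[
t_{ab}\ \longrightarrow\ t_{ab}+hx_a\ \longrightarrow\ t_{ab}+hx_a+h/R,
\]
followed by the same two edges traversed backwards with negative sign. Then (\ref{eq: grid}) holds, and the inserted edges cancel in every moment. For $(k,l)\in\mathcal J_q$ we therefore have
\[
h^{-k}|M_{kl}|\le nR^{-k}\le16q^3R^{-q/2}\le R^{-q/3},
\]
because $R^{q/6}\ge16^q\ge16q^3$. So Lemma \ref{lem: correction} applies. After the correction, each of the $q^2$ insertions has length at most $h(2+2/R+2R^{-q/4})\le4h$, and $4hq^2=1/(4q)$. The number of edges is $n+4q^2\le20Rq^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} (iii)]
Let $S_1=e^{A_1}\cdots e^{A_m}$, so that $S_1-e^X\in I_2$. Let $S_{j+1}=S_j^{\Gamma_j}$, where $\Gamma_j$ is given by Lemma \ref{lem: real polygon} with $q=2^j$. By Lemma \ref{lem: doubling}, $S_j-e^X\in I_{2^j}$. Hence $S_J$ has order $p$ when $J=\lceil\log_2(p+1)\rceil$. Its number of factors is at most
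\[
m\prod_{j=1}^{J-1}\left(20R\cdot8^j\right)\le m\exp\left(C(\log p)^2\right).
\]
For each letter, the moduli of its coefficients have sum at most $\prod_{j\ge1}(1+2^{-j-2})\le e^{1/4}<2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: simulation}]
Substitute $A_i=-\ii tH_i/\tau$ into the splitting $S$ of Theorem \ref{thm: main} (iii). Since $\sum_i\|A_i\|\le1$, the degree $k$ parts of $S$ and $e^X$ have norms at most $2^k/k!$ and $1/k!$. Thus
\[
\|S-e^X\|\le2\sum_{k>p}\frac{2^k}{k!}\le2e^4\,2^{-p}.
\]
Both operators are unitary, so $\|S^\tau-e^{\tau X}\|\le2e^4\tau2^{-p}$. Now take $p=\lceil\log_2(2e^4\tau/\varepsilon)\rceil$.
\end{proof}

\subsubsection{The complex case}

Inside a sector we cannot retrace an edge, so the long steps required by Lemma \ref{lem: correction} have to cancel for another reason. If $\phi$ is a holomorphic polynomial and $\zeta$ is a primitive $N$-th root of unity with $N>k\deg\phi$, then
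\[
\frac1N\sum_{j=0}^{N-1}\phi(\zeta^j)^k=\phi(0)^k.
\]
We choose $\phi$ to approximate a conformal map of the disc into a narrow sector, with $\phi(0)=1$ and $\phi(1)>R$. Some of the steps $\phi(\zeta^j)$ are then long, yet their power sums are the same as if all were equal to $1$. The moments also involve the bases of the edges. To deal with these, we repeat the pattern many times and switch it on and off slowly.

\begin{lem}\label{lem: complex polygon}
There are absolute constants $C_0\ge8$ and $C_1$ such that, whenever $0<\vartheta\le1$ and $q\ge C_0/\vartheta$, there is a $q$-balanced polygon with at most $e^{C_1/\vartheta}q^8$ edges, all positive, whose steps lie in $\Sigma_\vartheta$.
\end{lem}

\begin{proof}
We begin with the polynomial. Put
\[
\psi(z)\triangleq(1-\rho z)^{-\vartheta/8},\qquad\rho\triangleq1-(2R)^{-8/\vartheta}.
\]
For $|z|\le1$ we have $|\arg\psi(z)|\le\pi\vartheta/16$ and $|\psi(z)|\ge2^{-1/8}$. So $\psi(z)$ lies in the convex set
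\[
\Omega\triangleq\{w\in\Sigma_{\vartheta/4}:\re w\ge1/2\},
\]
which also contains $1$. The Taylor coefficients of $\psi$ satisfy $\psi_0=1$, $0\le\psi_\nu\le\rho^\nu$ and $\sum_\nu\psi_\nu=\psi(1)=2R$. Let
\[
D\triangleq\left\lceil\frac1{1-\rho}\log\frac{20}{\vartheta(1-\rho)}\right\rceil,\qquad\phi(z)\triangleq\sum_{\nu=0}^D\psi_\nu z^\nu.
\]
Then $|\phi-\psi|\le\rho^D/(1-\rho)\le\vartheta/20$ on the closed unit disc. Set
\[
N\triangleq200qD,\quad\zeta\triangleq e^{2\pi\ii/N},\quad n\triangleq R^3N^8,\quad\mu\triangleq\frac1{2n},\quad h\triangleq R\mu\le1.
\]
Since $\log D=O(1/\vartheta)$, we have $2n\le e^{C_1/\vartheta}q^8$ with $C_1$ absolute. We choose $C_0\ge8$ so large that $q\ge C_0/\vartheta$ implies $2n\le2^q$.

Next we define the polygon. As $|\zeta^\nu-1|\ge4/N$ for $0<\nu<N$, the polynomial $\Phi(z)\triangleq\sum_{\nu=1}^D\psi_\nu z^\nu/(\zeta^\nu-1)$ satisfies
\begin{equation}\label{eq: Phi}
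\Phi(0)=0,\qquad\Phi(\zeta z)-\Phi(z)=\phi(z)-1,\qquad|\Phi(z)|\le RN/2\quad(|z|\le1).
\end{equation}
Let $\chi:\mathbb R\to[0,1]$ vanish outside $(0,1)$, equal $1$ on $[\frac13,\frac23]$, satisfy $\chi(1-x)=\chi(x)$, and be a constant multiple of $\int_0^xy^q(\frac13-y)^q\,dy$ on $[0,\frac13]$. It is of class $C^q$. Markov's inequality for polynomials of degree at most $2q+1$ on an interval of length $\frac13$ gives
\begin{equation}\label{eq: chi}
|\chi^{(i)}|\le(54q^2)^i,\qquad0\le i\le q.
\end{equation}
Write $\chi_j=\chi(j/n)$ and
\[
w_j\triangleq\frac jn+\mu\chi_j\Phi(\zeta^j),\qquad0\le j\le n.
\]
Let $\Gamma$ be the polygon with the $2n$ positive edges
\[
w_j\ \longrightarrow\ w_{j+1}-\mu\ \longrightarrow\ w_{j+1},\qquad0\le j<n.
\]
It runs from $0$ to $1$, and all its vertices have modulus at most $2$. In the $j$-th pair, the second edge has step $\mu=h/R$ and the first has step $\mu y_j$, where
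\begin{align}
y_j&=1+\chi_{j+1}\Phi(\zeta^{j+1})-\chi_j\Phi(\zeta^j)\nonumber\\
&=(1-\chi_j)+\chi_j\phi(\zeta^j)+(\chi_{j+1}-\chi_j)\Phi(\zeta^{j+1}).\label{eq: steps}
\end{align}
The last term has modulus at most $27q^2RN/n\le1/(20q)\le\vartheta/20$. By the convexity of $\Omega$,
\begin{equation}\label{eq: near Omega}
\operatorname{dist}(y_j,\Omega)\le\vartheta/10.
\end{equation}

We now estimate the moments. Fix $(k,l)\in\mathcal J_q$. The second edges of the pairs contribute at most $2^qn\mu^k$ to $|M_{kl}(\Gamma)|$. The first edges contribute $\mu^k\sum_{j=0}^{n-1}G(j/n,\zeta^j)$, where
\[
G(x,z)\triangleq\Big(1+\chi\big(x+\tfrac1n\big)\Phi(\zeta z)-\chi(x)\Phi(z)\Big)^k\big(x+\mu\chi(x)\Phi(z)\big)^l.
\]
This is a polynomial in $z$ of degree at most $3qD<N$, say $G=\sum_{\nu=0}^{N-1}G_\nu(x)z^\nu$. Since $\Phi(0)=0$, we have $G_0(x)=x^l$. For $\nu\ge1$, the function $G_\nu$ is of class $C^q$ and vanishes outside $(-1/n,1)$. In particular, $G_\nu(j/n)=0$ for integers $j\notin[0,n-1]$.

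Let $|x|\le1$ and $|z|=1$. By (\ref{eq: Phi}) and (\ref{eq: chi}), $G$ is a product of at most $3q$ factors whose $i$-th derivatives in $x$ are bounded by $2RN(54q^2)^i$ for $0\le i\le q$. The Leibniz rule gives
\[
|\partial_x^qG|\le(2RN)^{3q}(162q^3)^q\le(R^3N^6)^q.
\]
By Cauchy's estimate, the same bound holds for $G_\nu^{(q)}$ when $\nu\ge1$. The $q$-th difference of the sequence $(G_\nu(j/n))_{j\in\mathbb Z}$ thus has at most $n+q\le2n$ non-zero terms, each bounded by $(R^3N^6/n)^q=N^{-2q}$. Summing by parts $q$ times, we obtain for $0<\nu<N$
\[
\Big|\sum_{j\in\mathbb Z}G_\nu(j/n)\zeta^{\nu j}\Big|\le\frac{2nN^{-2q}}{|1-\zeta^\nu|^q}\le2nN^{-q}.
\]
It follows that $|\sum_{j=0}^{n-1}G(j/n,\zeta^j)|\le n+2nN^{1-q}\le2n$. Altogether,
\[
|M_{kl}(\Gamma)|\le2^{q+1}n\mu^k\le4^qR^{-q}h^k\le h^kR^{-q/3},
\]
which is (\ref{eq: small moments}).

It remains to locate the grid. Since $|\phi'|\le2RD$ on the unit circle, consecutive terms of the sequence $|\phi(\zeta^j)|/R$ differ by at most $4\pi D/N<1/(10q)$. This sequence exceeds $1$ at $j=0$ and is less than $1/4$ at $j=N/2$. So there are distinct indices $j_1,\dots,j_q\in[0,N/2]$ such that $x_a\triangleq\phi(\zeta^{j_a})/R$ satisfies
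\[
\frac{q+a}{2q}-\frac1{10q}\le|x_a|\le\frac{q+a}{2q}.
\]
Consider the pairs of edges with the distinct indices
\[
j=\frac n2+\frac{bn}{10q}+j_a,\qquad1\le a,b\le q.
\]
For these we have $j\equiv j_a\pmod N$ and $\chi_j=\chi_{j+1}=1$. By (\ref{eq: steps}), the first edge of such a pair has step $hx_a$. Its base $t_{ab}=w_j$ satisfies $t_{ab}-t_{ab'}=(b-b')/(10q)$. Hence (\ref{eq: grid}) holds, and Lemma \ref{lem: correction} yields a $q$-balanced polygon.

The correction changes each step by at most $\mu R^{1-q/4}\le\mu8^{-q}\le\mu\vartheta/10$. By (\ref{eq: near Omega}), each new step, divided by $\mu$, is within $\vartheta/5$ of $\Omega$. Points of $\Omega$ have modulus at least $1/2$. The step is therefore non-zero, and its argument is at most $\vartheta/4+\arcsin(2\vartheta/5)<\vartheta$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main} (i) and (ii)]
Let $0<\kappa\le1$. Let $j_0$ be the least integer with $C_02^{-j_0}\le\kappa/4$, and put $p_0=2^{j_0}-1$. Note that $p_0$ depends only on $\kappa$. Let $J=\lceil\log_2(p+1)\rceil$. For $j_0\le j<J$, apply Lemma \ref{lem: complex polygon} with
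\[
q=2^j,\qquad\vartheta=\vartheta_j\triangleq C_02^{-j}+\frac\kappa{2J}.
\]
This is allowed, since $2^j\ge C_0/\vartheta_j$ and $\sum_j\vartheta_j\le\kappa\le1$. By Lemma \ref{lem: doubling}, the steps of the $j$-th polygon form a scheme raising order $2^j-1$ to order $2^{j+1}-1$. When schemes are applied in succession, their entries multiply and the arguments add. We thus obtain a scheme with entries in $\Sigma_\kappa$ which raises order $p_0$ to order $p$. (If $J\le j_0$, it is the scheme with the single entry $1$.) Its number of entries is at most
\[
\prod_{j_0\le j<J}e^{2C_1J/\kappa}\,2^{8j}\le\exp\left(C\kappa^{-1}(\log p)^2\right).
\]

For (i), take $\kappa=\theta/2$. Lemma \ref{lem: existence} (a) provides a splitting of order $p_0$ with coefficients in $\Sigma_{\theta/2}$, whose number of factors depends only on $m$ and $\theta$. Apply the above scheme to it.

For the first assertion of (ii), take $\kappa=\frac12(\theta-\frac\pi{2r+2})$. Lemma \ref{lem: existence} (b) provides a scheme in $\Sigma_{\theta-\kappa}$, depending only on $r$ and $\theta$, which raises order $r$ to order $p_0$. Follow it by the above scheme.

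For the second assertion of (ii), let $S=e^X+E$ with $E\ne0$ homogeneous of degree $r+1$. Then
\[
\prod_j\delta_{\gamma_j}S\equiv e^{(\sum_j\gamma_j)X}+\Big(\sum_j\gamma_j^{r+1}\Big)E\pmod{I_{r+2}}.
\]
If this has order $p>r$, then $\sum_j\gamma_j=1$ and $\sum_j\gamma_j^{r+1}=0$. The latter is impossible when $(r+1)\theta<\pi/2$, because every $\gamma_j^{r+1}$ then has positive real part.
\end{proof}

\begin{rem}
Our constants are large, and the formulae are not meant to compete with the optimised ones of low order. Order is understood throughout in the formal sense; error bounds for unbounded operators need the usual regularity assumptions, as in \cite{HO09}. A splitting of order $p$ has at least $p$ factors, since it must contain the alternating word $A_1A_2A_1\cdots$ of length $p$. We do not know whether polynomially many factors suffice.
\end{rem}

\section*{Appendix}

Here we prove the correction lemma. All vector norms below are maximum norms.

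\begin{proof}[Proof of Lemma \ref{lem: correction}]
Suppose that $z_1,\dots,z_q$ have modulus at most $2$ and satisfy $|z_a-z_{a'}|\ge|a-a'|/(10q)$. The moduli of the coefficients of the Lagrange polynomial $\prod_{a'\ne a}(z-z_{a'})/(z_a-z_{a'})$ have sum at most
\[
\frac{(30q)^{q-1}}{(a-1)!\,(q-a)!}\le\frac{(60q)^{q-1}}{(q-1)!}\le(60e)^q.
\]
Hence, for all $\xi\in\C^q$,
\[
\|\xi\|\le(60e)^q\max_{0\le l<q}\Big|\sum_a\xi_az_a^l\Big|.\tag{A.1}
\]
Define a linear map $L$ between spaces of dimension $q^2$ by
\[
(L\eta)_{kl}\triangleq\sum_{a,b}kx_a^{k-1}t_{ab}^l\eta_{ab},\qquad(k,l)\in\mathcal J_q.
\]
For each fixed $l$, apply (A.1) with the nodes $x_a$ to $\xi_a=x_a^{q-1}\sum_bt_{ab}^l\eta_{ab}$. Then, for each fixed $a$, apply it with the nodes $t_{ab}$. This gives $\|\eta\|\le4^q(60e)^{2q}\|L\eta\|$, so that $L$ is invertible.

Let $\Gamma_\eta$ be the polygon obtained by adding $h\eta_{ab}$ to the middle vertex of the pair $(a,b)$, and put $F(\eta)_{kl}\triangleq h^{-k}M_{kl}(\Gamma_\eta)$. Up to a term independent of $\eta$, $F(\eta)_{kl}$ equals
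\[
\sum_{a,b}\Big((x_a+\eta_{ab})^kt_{ab}^l+(R^{-1}-\eta_{ab})^k(t_{ab}+hx_a+h\eta_{ab})^l\Big).
\]
Let $\varrho\triangleq R^{-q/4}$ and $\|\eta\|\le\varrho$. Then $|R^{-1}-\eta_{ab}|\le2R^{-1/2}\le1$, and $(2R^{-1/2})^{q-1}\le2^q\varrho$ since $q\ge2$. Also $|t_{ab}+hx_a+h\eta_{ab}|\le4$. Consequently,
\[
\left|\frac{\partial F_{kl}}{\partial\eta_{ab}}-kx_a^{k-1}t_{ab}^l\right|\le k^22^{k+l}\varrho+(k+l)4^l2^q\varrho.
\]
There is thus an absolute constant $K$, independent of $R$, such that $\|L^{-1}\|\le K^q$ and $\|dF(\eta)-L\|\le K^q\varrho$ whenever $\|\eta\|\le\varrho$.

Choose the integer $R\ge2^{24}$ so that $K^2R^{-1/4}\le\frac12$ and $KR^{-1/12}\le\frac12$. On the ball $\|\eta\|\le\varrho$, the map $T(\eta)\triangleq\eta-L^{-1}F(\eta)$ has Lipschitz constant at most $K^{2q}\varrho\le\frac12$. By (\ref{eq: small moments}),
\[
\|T(0)\|\le K^qR^{-q/3}\le\varrho/2.
\]
So $T$ is a contraction of this ball into itself, and its fixed point satisfies $F(\eta)=0$. If the vertices of $\Gamma$ are real, then $T$ preserves real vectors and the fixed point is real.
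\end{proof}

\end{document}
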